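\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\kk{\Bbbk}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\OO{\mathcal{O}}
\def\EE{\mathcal{E}}
\def\TT{\mathcal{T}}
\def\cQ{\mathcal{Q}}
\def\mm{\mathfrak{m}}
\def\fa{\mathfrak{a}}
\DeclareMathOperator{\vdet}{vdet}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title[Fully algebraically closed skew fields]{Valuations, eigenvalues, and fully algebraically closed skew fields}
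\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct noncommutative division algebras that are fully algebraically closed in the sense of Cohn, with any prescribed algebraically closed center $\kk$. Over such an algebra every square matrix has a nonzero singular (left) eigenvalue unless it is strictly triangularizable over $\kk$, and every non-invertible square matrix of generalized polynomials becomes singular at some point. As an application, we extend the asymptotic rank conjecture of Makar-Limanov from polynomials to polynomial matrices. The proof is a Newton process on nested balls. Each ball defines a valuation on a fixed finite-dimensional space, and the process stops because the Jordan-H\"older bijections between these valuations eventually preserve order.
\end{abstract}

\maketitle

{\bf keywords}: algebraically closed skew fields, singular eigenvalues, valuations, adapted bases

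\tableofcontents

\section{Introduction}

This paper has two goals:

$\bullet$ To solve Cohn's problem on the existence of noncommutative {\it fully algebraically closed} skew fields.

$\bullet$ To deduce that a non-invertible matrix of noncommutative polynomials has values on $N\times N$ matrices whose kernels have dimension at least $(1-\varepsilon)N$.

Throughout, $\kk$ is an algebraically closed field of arbitrary characteristic. Algebras and unadorned tensor products are over $\kk$.

Let $\Omega$ be a division ring and $A\in \Mat_n(\Omega)$. An element $a\in\Omega$ is a {\it singular eigenvalue} of $A$ if $A-a:=A-aI_n$ is not invertible. If $A$ is conjugate to a triangular matrix by a matrix with central entries, then its singular eigenvalues are the diagonal entries. Cohn \cite[Section 8.1]{C2} calls $\Omega$ {\it fully algebraically closed} if every other square matrix over $\Omega$ has a nonzero singular eigenvalue in $\Omega$. To the best of our knowledge, the existence of a noncommutative example has remained open in every characteristic. Our main result supplies one.

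\begin{theorem}[Section \ref{sec:main proofs}]\label{th:FAC}
There is a noncommutative division algebra $\Omega$ with center $\kk$ such that every $A\in \Mat_n(\Omega)$, $n\ge1$, either has a nonzero singular eigenvalue in $\Omega$ or is conjugate under $GL_n(\kk)$ to a strictly triangular matrix.
\end{theorem}

\begin{example}
The matrix $A=\begin{pmatrix} b&-b^2\\ 1&-b\end{pmatrix}$ has square zero. Nevertheless, $a\neq0$ is a singular eigenvalue of $A$ precisely when $y=a^{-1}$ satisfies $yb-by=1$. Theorem \ref{th:FAC} provides such an $a$ for every noncentral $b$. Over the real quaternions every square matrix has a singular eigenvalue, by a theorem of Wood \cite{W}, but the choice $b=i$ shows that they are not fully algebraically closed.
\end{example}

Denote by $\Omega\langle y\rangle$ the free product of $\Omega$ and $\kk[y]$. Its elements are the {\it generalized polynomials}, that is, sums of monomials $c_0yc_1\cdots yc_j$ with $c_i\in\Omega$.

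\begin{theorem}[Section \ref{sec:main proofs}]\label{th:matrix equations}
Let $\Omega$ be as in Theorem \ref{th:FAC}. If a square matrix $P(y)$ over $\Omega\langle y\rangle$ is not invertible over $\Omega\langle y\rangle$, then $P(a)$ is singular for some $a\in\Omega$.
\end{theorem}

The closest earlier result is due to Makar-Limanov \cite{ML}. In characteristic zero he constructed a skew field with this property for $1\times1$ matrices. Kolesnikov simplified the construction \cite{K1}, proved that a generalized polynomial with more than one homogeneous component has a nonzero root there, and compared this notion of closedness with Cohn's \cite{K2}. Unlike in the commutative case, a theorem on one equation does not yield eigenvalues, because the Dieudonn\'e determinant of $A-y$ is not a generalized polynomial.

The construction has a consequence in which no skew fields appear.

\begin{theorem}[Section \ref{sec:kernels}]\label{th:kernel}
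Let $P$ be a square matrix over the free algebra $\kk\langle x_1,\ldots,x_m\rangle$ which is not invertible over it. For every $\varepsilon>0$ there are $N\geq1$ and $X_1,\ldots,X_m\in \Mat_N(\kk)$ such that
$$\dim\ker P(X_1,\ldots,X_m)\ge(1-\varepsilon)N\ .$$
\end{theorem}

For instance, if $M_1,\ldots,M_m\in\Mat_n(\kk)$ are not jointly nilpotent, then $\sum M_i\otimes X_i$ can be given the eigenvalue $1$ with geometric multiplicity at least $(1-\varepsilon)N$. For a $1\times1$ matrix $P$ the statement is the asymptotic rank conjecture of Makar-Limanov, whose proof was recently given by Yan, Shen and Yang \cite{YSY}. We do not address the finer question of whether the rank can be kept bounded \cite{RV}. Nor do we claim that an arbitrary division algebra embeds in a fully algebraically closed one.

Our main tool comes from Berenstein and Grigoriev \cite{BG}: two valuations on one vector space have a common adapted basis, and this basis matches their values by the {\it Jordan-H\"older} (JH) bijection. We look for an eigenvalue by shrinking balls in a valued division algebra. The difficulty is that a cluster of eigenvalues might never split while the radii converge to a nonzero limit. Each ball, however, defines a valuation on a fixed finite-dimensional space of functions. Passing to a smaller ball can only lower degrees, and once the degrees are constant, the JH-bijection can only remove inversions. Hence some ball is {\it stable} (Proposition \ref{pr:stable}). We apply this twice: first to find coordinates in which $\det(A-y)$ is computed without cancellation, and then to find a function with a simple zero which follows the cluster. This reduces Theorem \ref{th:FAC} to a noncommutative Hensel lemma and two statements on commuting variables (Section \ref{sec:eigenvalues}). We prove these in Section \ref{sec:quantized}.

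Several other ingredients are borrowed. Successive approximation in a skew field of series is the method of \cite{ML}. Lemma \ref{le:localization} is the localization technique of Cohn \cite{C1} and Lichtman \cite{L}, and Lemma \ref{le:PBW} uses the commutator filtration, as in Kapranov \cite{Ka}. Removing cancellations from a determinant by a change of basis is Murota's combinatorial relaxation \cite{Mu}, developed for Dieudonn\'e determinants by Hirai \cite{H}.

\section{Singular eigenvalues over valued division algebras}\label{sec:eigenvalues}

In this section $\Omega$ is a division algebra with a surjective valuation $v:\Omega^\times\to\QQ$ such that $v(ab)=v(a)+v(b)$. Our conventions on valuations and their tensor products are in Section \ref{sec:appendix}. The valuation of a vector is the minimum over its entries. The letter $\Delta$ always denotes a finitely generated division subalgebra of $\Omega$.

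For a square matrix $M$, let $\vdet M$ be the value of $v$ on its Dieudonn\'e determinant, with $\vdet M=\infty$ for singular $M$. It is additive on products and on block triangular matrices, so Cramer's rule and Schur's formula hold for $\vdet$. Gaussian elimination shows that $\vdet M\ge0$ if all $v(M_{ij})\geq0$. Rescaling rows and columns according to Egerv\'ary's theorem, we obtain
\begin{equation}\label{eq:hadamard}
\vdet M\ge\min_{\sigma}\sum_i v(M_{i,\sigma(i)})\ ,
\end{equation}
where $\sigma$ runs over bijections from rows to columns.

\subsection{Newton closed division algebras}

A {\it ball} is a set $B=B(a,r)=\{y\in\Omega: v(y-a)>r\}$ with $a\in\Omega$, $r\in\QQ$. Put $z=y-a$ and identify $c_0zc_1\cdots zc_j$ with $c_0\otimes\cdots\otimes c_j$. Then each $F\in\Omega\langle y\rangle$ is a sum of {\it Taylor coefficients} $F_j\in\Omega^{\otimes(j+1)}$. For $F\ne0$ set
$$v_B(F)=\min_j\,(v(F_j)+jr)\ .$$
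The least $j$ attaining the minimum is the {\it degree} $d_B(F)$ of $F$ on $B$. The pair $\nu_B=(v_B,d_B)$, ordered lexicographically, is a valuation. Moving the center within $B$ adds only terms with larger $v_B$, so $\nu_B$ depends only on $B$. Also $v_B(FG)\ge v_B(F)+v_B(G)$, and $v(F(y))\ge v_B(F)$ for $y\in B$.

All of this extends to the completion $\OO_B$ of $\Omega\langle y\rangle$ with respect to $v_B$. Elements of $\OO_B$ restrict to smaller balls and take values in the completion of $\Omega$. We call $F\in\OO_B$ {\it rational} if it is an entry of $Q^{-1}$ for a square matrix $Q$ over $\Omega\langle y\rangle$ which is invertible over $\OO_B$. The rational elements form a subalgebra containing $\Omega\langle y\rangle$. If $\Delta$ contains $a$ and the coefficients of $Q$, then $F_j\in\Delta^{\otimes(j+1)}$ for all $j$.

\begin{definition}
We call $\Omega$ {\it Newton closed} if the following hold for all $\Delta$, all $\rho\in\QQ$ and all balls $B$.

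(N1) There is $\lambda\in\Omega$ commuting with $\Delta$ such that $v(\sum p_j\lambda^j)=\min(v(p_j)+j\rho)$ for all $p_j\in\Delta$. We call such a $\lambda$ {\it generic of value $\rho$} over $\Delta$.

(N2) If $p=\sum p_j\lambda^j$ is a nonzero polynomial over $\Delta$ and $\min(v(p_j)+j\rho)$ is attained at least twice, then there is $\lambda\in\Omega$ commuting with $\Delta$ such that $v(\lambda)=\rho$ and $v(p(\lambda))$ exceeds this minimum.

(N3) Every rational $\Phi\in\OO_B$ with $d_B(\Phi)=1$ has a zero in $B$.
\end{definition}

\begin{theorem}\label{th:local}
Let $\Omega$ be Newton closed and $A\in\Mat_n(\Omega)$. If $\vdet(A-a)>nr$, then $A$ has a singular eigenvalue in $B(a,r)$.
\end{theorem}

\begin{corollary}\label{cor:FAC}
A Newton closed $\Omega$ has all the properties listed in Theorem \ref{th:FAC}.
\end{corollary}

The proofs are given in Section \ref{sec:proof local}. Until the end of Section \ref{sec:eigenvalues} we assume that $\Omega$ is Newton closed. Generic elements are taken over a $\Delta$ containing all data chosen so far.

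\subsection{Polygonal functions on balls}

\begin{lemma}[Maximum principle]\label{le:maximum}
$v_B(F)=\inf_{y\in B}v(F(y))$ for every $F\in\OO_B$.
\end{lemma}

\begin{proof}
We may assume that $F$ is a polynomial and $B=B(0,r)$. We show by induction on $j$ that $\inf_Bv(F)\le v(F_j)+jr$ for all $F$. For $j=0$, evaluate at the center. Let $j\ge1$. If $\lambda$ is generic of value $0$, then $v(F(\lambda z))\le v(F_j(z))$, so we may assume $F=F_j\neq0$. If $j=1$, apply (N3) to $F-b$ with $v(b)$ slightly larger than $v_B(F)$.

Let $j\ge2$ and $\delta>0$. Write $F=\sum b_l\otimes L_l$, where $(b_l)$ is an adapted family in $\Omega^{\otimes(j-1)}$ and $L_l\in\Omega\otimes\Omega$. Take $l$ with $v(F)=v(b_l)+v(L_l)$. By the linear case there is $u\in B$ with $v(L_l(u))<v(L_l)+r+\delta$. Let $C_i\in\Omega^{\otimes j}$ result from substituting $u$ for the $i$-th occurrence of the variable in $F$. Then $C_j=\sum b_l\otimes L_l(u)$, so $v(C_j)<v(F)+r+\delta$.

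Let $\lambda$ be generic of value $0$. The component of degree $j-1$ of $F(y+\lambda u)$ is $\sum_i\lambda^{(i)}C_i$, where $\lambda^{(i)}$ multiplies the $i$-th tensor factor by $\lambda$. By genericity its valuation is $\min_iv(C_i)$. The inductive hypothesis for $F(y+\lambda u)$ now gives $\inf_Bv(F)<v(F)+jr+\delta$.
\end{proof}

\begin{definition}
A function $\varphi:B_0\to\RR\cup\{\infty\}$ on a ball, not identically $\infty$, is {\it polygonal} if for each $a\in B_0$ there are finitely many $c_0=\varphi(a),c_1,c_2,\ldots\in\RR\cup\{\infty\}$ such that
$$v_B(\varphi):=\inf_B\varphi=\min_j\,(c_j+jr)\quad\text{whenever }B=B(a,r)\subset B_0\ .$$
Its degree $d_B(\varphi)$ is the least $j$ attaining the minimum, and $\nu_B(\varphi)=(v_B(\varphi),d_B(\varphi))$.
\end{definition}

The degree is the right derivative in $r$ of a concave function, and it does not depend on the center. Thus for $a\in B$,
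\begin{equation}\label{eq:positive degree}
d_B(\varphi)>0\iff\varphi(a)>v_B(\varphi)\ .
\end{equation}
If $B=B(a,r)$ and $B'=B(a',r+h)\subset B$, then concavity at the center $a'$ gives
\begin{equation}\label{eq:shrink}
d_{B'}(\varphi)\le d_B(\varphi),\qquad v_{B'}(\varphi)\le v_B(\varphi)+h\,d_B(\varphi)\ ,
\end{equation}
and the second inequality is an equality if the first one is. By Lemma \ref{le:maximum}, the function $v(F(y))$ is polygonal for each nonzero $F\in\OO_{B_0}$, and the two definitions of $\nu_B$ agree.

A {\it pencil} is a square matrix over $\Omega\langle y\rangle$ with entries of degree at most $1$ in $y$. Let $Q$ be an $n\times n$ pencil, and let $\Delta$ contain its coefficients and two elements $a$ and $z\ne0$. The ring $\Delta[\lambda]$ of polynomials in a central variable is Euclidean, so
\begin{equation}\label{eq:diagonal}
Q(a+\lambda z)=E(\lambda)\,\mathrm{diag}(p^{(1)},\ldots,p^{(n)})\,E'(\lambda)\ ,
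\end{equation}
where $E,E'$ are products of elementary matrices. We call $p=p^{(1)}\cdots p^{(n)}=\sum p_j\lambda^j$ a {\it line polynomial} of $(Q,a,z)$. For every $\lambda\in\Omega$ commuting with $\Delta$ we have $\vdet Q(a+\lambda z)=v(p(\lambda))$.

\begin{lemma}\label{le:pencil}
Let $\psi(y)=\vdet Q(y)$ for an $n\times n$ pencil $Q$.

(a) A line polynomial of $(Q,a,z)$ has degree at most $n$, and for all $j$ and $r$
\begin{equation}\label{eq:line}
v(p_j)+j(r-v(z))\ge \inf_{B(a,r)}\psi\ .
\end{equation}

(b) On any ball, $\psi$ is polygonal or identically $\infty$.

(c) If $Q=A-y$, then $v(p_n)=nv(z)$, and $v_{B(a,r)}(\psi)\le nr$.

(d) Given $\Delta$ and $y,y'\in B$, there is $y''\in B$ such that $\psi(y'')\le\min(\psi(y),\psi(y'))$ for all pencils $Q$ with coefficients in $\Delta$.
\end{lemma}

\begin{proof}
Substituting a generic $\lambda$ of very negative value and using \eqref{eq:hadamard}, we get the bound on the degree and the first claim of (c). Letting the value of a generic $\lambda$ decrease to $r-v(z)$, we get \eqref{eq:line}, and then the rest of (c).

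For (b), put $c_j=\inf_z(v(p_j)-jv(z))$, so that $c_0=\psi(a)$. By \eqref{eq:line} and \eqref{eq:hadamard}, $c_j+jr\ge\inf_{B(a,r)}\psi>-\infty$. Conversely, $\psi(a+z)=v(p(1))\ge\min(c_j+jr)$ if $v(z)>r$.

For (d), we may assume $y\ne y'$. Take $y''=y+\lambda(y'-y)$ with $\lambda$ generic of value $0$. A line polynomial of $(Q,y,y'-y)$ gives $\psi(y'')=\min v(p_j)\le\min(v(p(0)),v(p(1)))$.
\end{proof}

\subsection{Stable balls and Jordan-H\"older bijections}

Let $W$ be a finite-dimensional vector space. Suppose that to each nonzero $w\in W$ is attached a polygonal function $\varphi_w$ on $B_0$, with $\varphi_{cw}=\varphi_w$ for $c\in\kk^\times$ and $\varphi_{w+w'}\ge\min(\varphi_w,\varphi_{w'})$. Then every ball $B\subset B_0$ defines a valuation $\nu_B(w):=\nu_B(\varphi_w)$ on $W$.

\begin{proposition}\label{pr:stable}
Every nonempty set $\mathcal A$ of balls in $B_0$ contains a ball $B$ with the following property. For each $B'\in\mathcal A$ contained in $B$, one has $d_{B'}=d_B$ on $W$, and the valuations $\nu_B$ and $\nu_{B'}$ have the same adapted bases.
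\end{proposition}

We call such a ball {\it stable} for $W$ in $\mathcal A$.

\begin{proof}
Let $b_1,\ldots,b_m$ be a basis adapted to $\nu_B$. An {\it inversion} is a pair $(i,j)$ with $d_B(b_i)>d_B(b_j)$ and $v_B(b_i)<v_B(b_j)$. By Lemma \ref{le:JH}, the sum $\sum d_B(b_i)$ and the number of inversions do not depend on the basis. Choose $B=B(a,r)\in\mathcal A$ with the least sum and, subject to this, the fewest inversions.

Let $B'=B(a',r+h)\subset B$ belong to $\mathcal A$. By Lemma \ref{le:JH} we may take $(b_i)$ adapted to both $\nu_B$ and $\nu_{B'}$. Minimality of the sum and \eqref{eq:shrink} give $d_{B'}(b_i)=d_B(b_i)$ for all $i$. So the JH-bijection $\nu_B(b_i)\mapsto\nu_{B'}(b_i)$ is the shear
$$(t,d)\mapsto(t+hd,d)\ .$$
Since $h\ge0$, it creates no inversions. By the choice of $B$ it removes none. Hence it preserves the lexicographic order among the values of the $b_i$. Therefore, in any linear combination of the $b_i$, the same terms are minimal for $\nu_B$ and for $\nu_{B'}$. Thus the two valuations have the same degrees and the same flag of subspaces.
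\end{proof}

\subsection{Leading terms in spaces closed under the difference quotient}

Let $\partial$ be the continuous linear map from $\OO_B$ to the completion of $\OO_B\otimes\OO_B$ with
$$\partial\Omega=0,\qquad\partial y=1\otimes1,\qquad\partial(FG)=(F\otimes1)\,\partial G+\partial F\,(1\otimes G)\ .$$
This is the free difference quotient (cf.\ \cite{Vo}). A subspace $W\subset\OO_B$ is {\it $\partial$-closed} if $\partial W\subset W\otimes W$.

\begin{lemma}\label{le:factor}
Let $W$ be finite-dimensional and $\partial$-closed. Let $\Phi_1,\ldots,\Phi_q$ be the elements of degree $1$ in a basis of $W$ adapted to $\nu_B$. Every $w\in W$ of degree $d\ge1$ can be written as
\begin{equation}\label{eq:factor}
w=\sum c_0\Phi_{i_1}c_1\cdots\Phi_{i_d}c_d+w',\qquad\nu_B(w')>\nu_B(w)\ ,
\end{equation}
where the sum is finite, $c_l\in\Omega$, and $\sum_l v(c_l)+\sum_l v_B(\Phi_{i_l})=v_B(w)$ in each term. In particular, $q\geq1$ if such a $w$ exists.
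\end{lemma}

\begin{proof}
Put $\Gamma=\gr\Omega$ and $M=\Gamma\otimes\Gamma$. The graded algebra of $(\OO_B,\nu_B)$ is the tensor algebra of the $\Gamma$-bimodule $M$. Let $L\subset M$ be the sub-bimodule generated by the leading terms of the $\Phi_i$. Let $T\in\Gamma^{\otimes(d+1)}=M^{\otimes_\Gamma d}$ be the leading term of $w$. We must show that $T\in L^{\otimes_\Gamma d}$.

The iterate $\partial^{d-1}$ cuts a monomial at $d-1$ occurrences of the variable in all possible ways. So $\partial^{d-1}T$ is a sum of $d$ copies of $T$. In the $i$-th copy the remaining variable lies in the $i$-th tensor factor, so the copies belong to different direct summands. Hence $\partial^{d-1}T\neq0$, and it is the leading term of $\partial^{d-1}w\in W^{\otimes d}$. By Lemma \ref{le:tensor} it lies in $(\gr W)^{\otimes d}$. Taking the $i$-th summand, we find
$$T\in M^{\otimes_\Gamma(i-1)}\otimes_\Gamma L\otimes_\Gamma M^{\otimes_\Gamma(d-i)},\qquad i=1,\ldots,d\ .$$
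Since $\Gamma$ is a graded division ring, inclusions of graded one-sided modules split. Thus $(L\otimes_\Gamma Y)\cap(M\otimes_\Gamma Y')=L\otimes_\Gamma Y'$ for graded left modules $Y'\subset Y$. By induction, the intersection of the $d$ subspaces above is $L^{\otimes_\Gamma d}$.
\end{proof}

\subsection{Adapted bases and determinants without cancellation}\label{sec:schur}

Let $P(y)=A-y$ with $A\in\Mat_n(\Omega)$, and suppose that $P(y)$ is invertible for all $y$ in a ball $B$. Put $G(y)=P(y)^{-1}$ and
$$\psi(y)=\vdet P(y),\qquad\varphi_x(y)=\psi(y)+v(G(y)x)\quad(0\ne x\in\kk^n)\ .$$
By Cramer's rule, $\varphi_x$ is the minimum of $\vdet$ over the $n$ pencils obtained by replacing a column of $P$ with $x$. So it is polygonal, and Proposition \ref{pr:stable} applies to $W=\kk^n$.

Let $I,J\subset\{1,\ldots,n\}$ with $|I|=|J|$. We call $(I,J)$ {\it regular} on $B$ if the submatrix $P_{IJ}$ is invertible over $\OO_B$. In that case let $H$ be the $n\times n$ matrix with $P_{IJ}^{-1}$ in rows $J$ and columns $I$, and zeros elsewhere. Put
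$$U=1-PH,\qquad V=1-HP,\qquad\widetilde S=P-PHP\ .$$
The only nonzero block of $\widetilde S$ is the Schur complement $S$, in rows $I^c$ and columns $J^c$. Write $(X\odot Y)_{ij}=\sum_lX_{il}\otimes Y_{lj}$. The Leibniz rule gives
\begin{equation}\label{eq:closed}
\partial H=H\odot H,\quad\partial U=U\odot H,\quad\partial V=H\odot V,\quad\partial\widetilde S=-U\odot V\ .
\end{equation}
So the entries of these four matrices span a $\partial$-closed space $W_{IJ}$ of rational elements.

\begin{proposition}\label{pr:no cancellation}
Suppose that the standard basis of $\kk^n$ is adapted to the valuation $\alpha(x)=v_B(\varphi_x)$. Then there is a pair $(I,J)$, regular on $B$, such that $\vdet P_{IJ}$ is constant on $B$ and
\begin{equation}\label{eq:no cancellation}
v_B(\psi)=\vdet P_{IJ}+\min_\sigma\sum_{i\in I^c}v_B(S_{i,\sigma(i)})\ .
\end{equation}
\end{proposition}

\begin{proof}
Let $B=B(a,r)$, $\beta=v_B(\psi)$ and $\alpha_j=\alpha(e_j)$. Fix a rational $\delta>0$.

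{\it Step 1. There is $y\in B$ with $\psi(y)\le\beta+\delta$ and $\varphi_x(y)\le\alpha(x)+\delta$ for all $x\ne0$.}

For $y\in B$ put $m(y)=\psi(y)+\sum\varphi_{b_i}(y)$, where $(b_i)$ is a basis adapted to the valuation $x\mapsto\varphi_x(y)$. This function is bounded below. Choose $y$ with $m(y)<\inf m+\delta$. Suppose that one of the required inequalities fails. By Lemma \ref{le:pencil}(d) there is $y''\in B$ at which none of $\psi,\varphi_x$ is larger than at $y$, and one of them is smaller by more than $\delta$. Take a basis adapted to the valuations at both $y$ and $y''$. Such a decrease must then occur for $\psi$ or for a basis vector. Thus $m(y'')<m(y)-\delta$, a contradiction.

{\it Step 2. At this point $y$, the matrix $G=G(y)$ satisfies}
\begin{equation}\label{eq:resolvent}
v(G_{lj})+\alpha_l-\alpha_j\ge-r-3\delta\ .
\end{equation}

Let $z\neq0$, $v(z)>r+\delta$, and let $p$ be a line polynomial of $(P,y,z)$. By \eqref{eq:line}, $v(p_j)>\beta+\delta\ge v(p_0)$ for $j\ge1$. So the constant term is strictly dominant in $p$, and hence in each factor $p^{(i)}$ in \eqref{eq:diagonal}. Let $\lambda$ be generic of value $0$. It follows that $G(y+\lambda z)$ is a convergent power series in $\lambda$, necessarily $\sum_j\lambda^jG(zG)^j$, and that $\psi(y+\lambda z)\le\beta+\delta$. Therefore $v(G(y+\lambda z)e_j)\ge\alpha_j-\beta-\delta$. By genericity, the same bound holds for the coefficient $GzGe_j$ of $\lambda$. Since $z$ is arbitrary, Lemma \ref{le:maximum} gives
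$$v(G\odot Ge_j)\ge\alpha_j-\beta-r-2\delta\ .$$
Write $Ge_j=\sum_tg_tx_t$, where $(g_t)$ is an adapted family in $\Omega$ and $0\ne x_t\in\kk^n$. Then $G\odot Ge_j=\sum_tGx_t\otimes g_t$, so each $v(Gx_t)+v(g_t)$ obeys the last bound. By Step 1, $v(Gx_t)\le\alpha(x_t)-\beta+\delta$. Thus $\alpha(x_t)+v(g_t)\ge\alpha_j-r-3\delta$. If the $l$-th coordinate of $x_t$ is nonzero, then $\alpha(x_t)\le\alpha_l$, because the standard basis is adapted. This gives \eqref{eq:resolvent}.

{\it Step 3. Choice of $(I,J)$.}

Define the {\it weight} of a matrix entry in position $(i,j)$ as its valuation plus $\alpha_i-\alpha_j$. The weight of a minor in rows $I$ and columns $J$ is its $\vdet$ plus $\sum_I\alpha_i-\sum_J\alpha_j$. Among all minors of $P(a)$, including the empty one, choose one for which the weight minus $|I|r$ is least and, subject to this, $|I|$ is least. This choice does not depend on $\delta$.

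Compare this minor with its neighbors of sizes $|I|-1$, $|I|$ and $|I|+1$. By the formulas of Cramer and Schur, the entries of $H(a)$ have weight $>-r$, those of $U(a)$ and $V(a)$ have weight $\ge0$, and those of $S(a)$ have weight $\ge r$. Hence $P_{IJ}$ is inverted in $\OO_B$ by a geometric series. Applying \eqref{eq:hadamard} to $P_{IJ}(a)^{-1}P_{IJ}$ and to its inverse shows that $\vdet P_{IJ}$ is constant on $B$. By \eqref{eq:closed},
$$\widetilde S(a+z)=\widetilde S(a)-\sum_{j\ge0}U(a)\,z\,(H(a)z)^j\,V(a)\ ,$$
so $v_B(S_{ij})+\alpha_i-\alpha_j\ge r$. Put $\kappa=|I^c|r-\sum_{I^c}\alpha_i+\sum_{J^c}\alpha_j$. Then
$$\inf_B\vdet S\ \ge\ \min_\sigma\sum_iv_B(S_{i,\sigma(i)})\ \ge\ \kappa\ .$$
On the other hand, $S(y)^{-1}$ is the submatrix of $G(y)$ in rows $J^c$ and columns $I^c$. So \eqref{eq:resolvent} and \eqref{eq:hadamard} give $\vdet S(y)\le\kappa+3n\delta$. Since $\delta$ is arbitrary, both inequalities above are equalities. Finally, $\psi=\vdet P_{IJ}+\vdet S$.
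\end{proof}

\subsection{Proofs of Theorem \ref{th:local} and Corollary \ref{cor:FAC}}\label{sec:proof local}

\begin{proof}[Proof of Theorem \ref{th:local}]
Suppose that $P(y)=A-y$ is invertible at all points of the given ball $B_0$. We keep the notation of Section \ref{sec:schur}. Call a ball $B\subset B_0$ {\it active} if $d_B(\psi)>0$. By Lemma \ref{le:pencil}(c) and \eqref{eq:positive degree}, $B_0$ is active.

{\it Step 1. Choice of a ball.}

Choose a ball which is stable for $\kk^n$ among all active balls. After conjugating $A$ by an element of $GL_n(\kk)$, we may assume that the standard basis is adapted to it. Then Proposition \ref{pr:no cancellation} applies to all of its active sub-balls. Among these choose one with the most regular pairs. All smaller active balls have the same regular pairs. Let $W$ be the sum of the spaces $W_{IJ}$ over these pairs. Finally, among the active balls inside the last one, choose $B$ stable for $W$.

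After a translation, $B=B(0,r)$. Put $B_h=B(0,r+h)$ for rational $h>0$, and $\mu=d_B(\psi)\ge1$. The ball $B_h$ is active for small $h$. So a single pair $(I,J)$ satisfies the conclusion of Proposition \ref{pr:no cancellation} on $B_h$ for a sequence $h\to0$. Then $\vdet P_{IJ}$ is constant on $B$. Both sides of \eqref{eq:no cancellation} are affine in small $h$, whence
\begin{equation}\label{eq:germ}
\nu_B(\psi)=(\vdet P_{IJ},0)+\min_\sigma\sum_i\nu_B(S_{i,\sigma(i)})\ .
\end{equation}
Call $\sigma$ {\it leading} if it attains this minimum. For a leading $\sigma$ the degrees of the $S_{i,\sigma(i)}$ add up to $\mu$.

{\it Step 2. Choice of a function of degree one.}

Fix a decomposition \eqref{eq:factor} for every entry $w$ of $S$ of positive degree. There is such an entry, so $q\ge1$. Choose a rational $\eta>0$ so small that:

$\bullet$ $\psi$, the $\Phi_i$ and the nonzero entries of $S$ have the same degrees on $B_{2\eta}$ as on $B$;

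$\bullet$ $v_{B_\eta}(w')>v_{B_\eta}(w)$ in each chosen decomposition;

$\bullet$ $\sum_iv_{B_\eta}(S_{i,\sigma(i)})$ is strictly larger for non-leading $\sigma$ than for leading $\sigma$.

Let $0<g<\eta$ be smaller than the gaps in all these strict inequalities. Put $\beta=v_{B_\eta}(\psi)$, choose $z\in B_\eta$ with $\delta:=\psi(z)-\beta<g$, and set
$$\epsilon=\min_i\,\bigl(v(\Phi_i(z))-v_{B_\eta}(\Phi_i)\bigr)\ge0\ .$$
By \eqref{eq:factor}, an entry $w$ of degree $d\geq1$ satisfies $v(w(z))\ge v_{B_\eta}(w)+\min(d\epsilon,g)$. The other entries satisfy $v(w(z))\ge v_{B_\eta}(w)$. Applying \eqref{eq:hadamard} to $S(z)$ and using \eqref{eq:germ}, we get $\delta\ge\min(\mu\epsilon,g)$. Therefore
\begin{equation}\label{eq:loss}
\mu\epsilon\le\delta<\eta\ .
\end{equation}
Let $\Phi$ be one of the $\Phi_i$ attaining $\epsilon$, and put $\beta'=v_{B_\eta}(\Phi)$. By (N3) there is $a\in B_{2\eta}$ with $\Phi(a)=0$. Put $u=z-a$. Then $v(u)>r+\eta$, and $u\ne0$ because $\Phi(z)\ne0$.

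{\it Step 3. An active ball on which $\Phi$ has degree zero.}

Let $p$ be a line polynomial of $(P,a,u)$. We have $v_B(\psi)=\beta-\mu\eta$ and $v_{B_{2\eta}}(\psi)=\beta+\mu\eta$. Applying \eqref{eq:line} to these two balls gives
$$v(p_j)\ge\beta+|j-\mu|\,\eta\ .$$
Since $v(p(1))=\psi(z)=\beta+\delta$, it follows that $v(p_\mu)=\beta+\delta$. Also $p_0\ne0$, because $P(a)$ is invertible. Hence
$$\rho=\min_{j<\mu}\frac{v(p_j)-v(p_\mu)}{\mu-j}$$
is a positive rational number, and $\min(v(p_j)+j\rho)$ is attained at $\mu$ and at some $j<\mu$. By (N2) there is $\lambda$ of value $\rho$, commuting with $a$, $u$ and the entries of $A$, such that $a'=a+\lambda u\in B_\eta$ satisfies
\begin{equation}\label{eq:gain}
\psi(a')>\beta+\delta+\mu\rho\ .
\end{equation}

Now expand $\Phi(a')=\sum_{j\ge1}f_j\lambda^j$, where $f_j$ is the value at $u$ of the $j$-th Taylor coefficient of $\Phi$ at $a$. From $v_B(\Phi)=\beta'-\eta$ we get $v(f_j)\ge\beta'+(j-1)\eta$. The sum $\sum f_j=\Phi(z)$ has valuation $\beta'+\epsilon<\beta'+\eta$, so $v(f_1)=\beta'+\epsilon$. Since $\rho>0$,
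\begin{equation}\label{eq:Phi}
v(\Phi(a'))=\beta'+\epsilon+\rho\ .
\end{equation}

Consider $B'=B(a',r+\eta+\epsilon+\rho)\subset B_\eta$. By \eqref{eq:shrink}, \eqref{eq:loss} and \eqref{eq:gain},
$$v_{B'}(\psi)\le\beta+\mu(\epsilon+\rho)<\psi(a')\ ,$$
so $B'$ is active. Since $B$ is stable for $W$, we get $d_{B'}(\Phi)=1$ and hence $v_{B'}(\Phi)=\beta'+\epsilon+\rho$. But then \eqref{eq:Phi} and \eqref{eq:positive degree} give $d_{B'}(\Phi)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:FAC}]
If $b\notin\kk$, then $yb-by-1$ has degree $1$ on a large ball, so it has a zero by (N3). Thus the center of $\Omega$ is $\kk$. Also $\Omega\ne\kk$, since $v$ is nontrivial.

Write $A=\sum a_iM_i$ with $M_i\in\Mat_n(\kk)$ and linearly independent $a_i\in\Omega$. If $(yA)^n=0$ over $\Omega\langle y\rangle$, then all products of $n$ of the $M_i$ vanish, so $A$ is strictly triangularizable over $\kk$. Otherwise Lemma \ref{le:maximum} gives $c\in\Omega^\times$ with $(cA)^n\ne0$, so that $cA$ is not nilpotent.

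Put $z=c^{-1}$ and let $p$ be a line polynomial of $(A-y,0,z)$. It is not a monomial. Indeed, otherwise all $p^{(i)}$ in \eqref{eq:diagonal} would be monomials, and $\lambda$ would act nilpotently on the cokernel of $cA-\lambda$, where it acts as $cA$. So for some $\rho$ the minimum of $v(p_j)+j\rho$ is attained at $n$ and at some $j<n$. By (N2) and Lemma \ref{le:pencil}(c), there is $a=\lambda z\neq0$ with $\vdet(A-a)>nv(a)$. Theorem \ref{th:local} gives a singular eigenvalue in $B(a,v(a))$, and this ball does not contain $0$.
\end{proof}

\section{Quantized fields and their extensions}\label{sec:quantized}

\subsection{Construction of Newton closed algebras}

A {\it flat algebra} is a $\kk[s]$-algebra $R$ in which the central element $s$ is not a zero divisor. We write $\overline R=R/sR$. {\it Complete} means $s$-adically complete and separated.

\begin{definition}
A {\it quantized field} is an algebra $D=R[s^{-1}]$, where $R$ is a complete flat algebra and $\overline R$ is a commutative field, finite over a purely transcendental extension of $\kk$ (of any transcendence degree). It carries the valuation $v=\gamma\cdot\mathrm{ord}_s$ for some rational $\gamma>0$. An {\it extension} of $D$ is a quantized field containing $D$ as a valued $\kk$-algebra.
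\end{definition}

By completeness, $D$ is a division algebra. The simplest example is $\kk((s))$. The element $s$ of $D$ need not remain central in an extension.

\begin{theorem}\label{th:extensions}
Let $D$ be a quantized field and $\rho,r\in\QQ$.

(a) Some extension contains an element $\lambda$ as in (N1), with $D$ in place of $\Delta$.

(b) For each polynomial $p$ over $D$ as in (N2), some extension contains an element $\lambda$ as in (N2), with $D$ in place of $\Delta$.

(c) Let $\Phi=\sum_{j\ge0}\Phi_j$ with $\Phi_j\in D^{\otimes(j+1)}$. Suppose that $v(\Phi_j)+jr\to\infty$ and that the least $j$ minimizing $v(\Phi_j)+jr$ is $1$. Then some extension contains $z$ with $v(z)>r$ and $\sum\Phi_j(z)=0$.
\end{theorem}

The proof occupies Sections \ref{sec:operations} and \ref{sec:proof extensions}.

\begin{corollary}\label{cor:existence}
If $\kk$ is countable, there is a Newton closed division algebra $\Omega$ such that each finitely generated division subalgebra of $\Omega$ embeds in a quantized field.
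\end{corollary}

\begin{proof}
We build extensions $D_0\subset D_1\subset\cdots$ and countable division subalgebras $\Omega_i\subset D_i$, starting from $\kk\subset\kk((s))$. There are countably many instances of (N1)--(N3) with data in $\Omega_i$, because a rational element is given by a finite matrix and its Taylor coefficients lie in tensor powers of $\Omega_i$. At each stage we solve one instance in an extension $D_{i+1}$ by Theorem \ref{th:extensions}, and let $\Omega_{i+1}$ be generated by $\Omega_i$ and the solution. A diagonal enumeration ensures that every instance is eventually treated. Take $\Omega=\bigcup\Omega_i$.
\end{proof}

\subsection{Operations on flat algebras}\label{sec:operations}

\begin{lemma}[Localization]\label{le:localization}
Let $R$ be a flat algebra such that $C=\overline R$ is a commutative domain, and let $\mathfrak p$ be a prime ideal of $C$. There is a homomorphism $R\to R_{\mathfrak p}$ to a complete flat algebra which reduces to $C\to C_{\mathfrak p}$. Each $R_{\mathfrak p}/s^m$ is an Ore localization of $R/s^m$. In particular, the condition $[R,R]\subset s^mR$ passes to $R_{\mathfrak p}$.
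\end{lemma}

\begin{proof}
In $R/s^m$ we have $(\ad a)^m=0$ for every $a$, so the preimage of $C\setminus\mathfrak p$ is a two-sided Ore set. Localization is exact, so the $s$-adic filtration of the localized ring has $m$ successive quotients, all equal to $C_{\mathfrak p}$. Take the inverse limit over $m$.
\end{proof}

\begin{lemma}[Dilatation]\label{le:dilatation}
Let $R$ be a flat algebra with $[R,R]\subset s^3R$. Let $(x_i)$ be a family in $R$ such that $C=\overline R$ is flat over the polynomial ring $\kk[X_i]$ via $X_i\mapsto\overline x_i$. Put $\fa=\sum C\overline x_i$ and $y_i=x_i/s$, and let $R'\subset R[s^{-1}]$ be generated by $R$ and the $y_i$.

(a) $\overline{R'}$ is the polynomial ring over $C/\fa$ in the $\overline y_i$.

(b) If $b\in R$ and $\overline b\notin\fa^{e+1}$, then $b\notin s^{e+1}R'$.
\end{lemma}

\begin{proof}
Order the indices, and let $P_d$ be the left $R$-span of the ordered monomials $y^\alpha$ of degree $\le d$. We have $[y_i,R]\subset s^2R$ and $[y_i,y_j]\in sR$. By induction on degree, $P_dP_{d'}\subset P_{d+d'}$, and reordering a word of length $d$ changes it by an element of $sP_{d-2}$. Thus $\overline{R'}$ is a commutative quotient of the polynomial ring in (a). Let $J=sP_1$, which is the preimage of $\fa$ in $R$. For (a) it suffices to show that a relation $\sum_{|\alpha|\le d}a_\alpha y^\alpha=0$ forces all $a_\alpha\in J$.

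We use induction on $d$, the case $d=0$ being trivial. Multiplying by $s^d$ and reducing, we get $\sum_{|\alpha|=d}\overline a_\alpha\overline x^\alpha=0$. The syzygies of the monomials of degree $d$ in $\kk[X_i]$ are generated by the relations $X_i\cdot X^{\beta+e_j}=X_j\cdot X^{\beta+e_i}$ with $|\beta|=d-1$. By flatness the same holds in $C$. So $a_\alpha\in J$ for $|\alpha|=d$, and the part of degree $d$ of our relation is a left $R$-combination of the elements
$$x_iy^{\beta+e_j}-x_jy^{\beta+e_i}=s\,(y_iy^{\beta+e_j}-y_jy^{\beta+e_i})\in sP_{d-1},\qquad sy^\alpha=x_ly^{\alpha-e_l}\ ,$$
where $y_l$ is the first letter of $y^\alpha$. Rewriting in this way gives a relation of degree $\le d-1$ whose coefficients agree with the old ones modulo $J$. This proves (a).

For (b), note that $s^mP_m\subset R$ reduces to $\fa^m$. So there is a largest $m$ with $b\in s^mP_m$, and $m\le e$. Write $b=s^m\sum_{|\alpha|\le m}a_\alpha y^\alpha$. Some $a_\alpha$ lies outside $J$, because $J\cdot s^mP_m\subset s^{m+1}P_{m+1}$. By (a), $b\notin s^{m+1}R'$.
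\end{proof}

Let $K$ be finite over a purely transcendental extension of $\kk$. Since $\kk$ is algebraically closed, $K\otimes K$ is a domain. Let $(C,\mm)$ be its localization at the kernel of the multiplication map $K\otimes K\to K$. The {\it order} of an element of $K\otimes K$ is its $\mm$-adic order in $C$.

\begin{lemma}[Dilatation along the diagonal]\label{le:diagonal}
Every nonzero element of $K\otimes K$ has finite order. Let $E$ be a flat algebra with $[E,E]\subset s^3E$ and $\overline E=K\otimes K$. There is a homomorphism $E\to\EE$ to a complete flat algebra, sending central elements to central elements, such that:

(a) $\overline\EE$ is a polynomial ring over $K$, and $\overline E\to\overline\EE$ is the multiplication map onto $K$.

(b) If $b\in E$ and $\overline b$ has order $e$, then the image of $b$ is not in $s^{e+1}\EE$.

(c) Let $M$ be a complete $E$-module without $s$-torsion such that $E$ acts on $M/sM$ through $K$. Then the action extends uniquely to $\EE$.
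\end{lemma}

\begin{proof}
We can write $K=K_0(T)$, where $K_0$ is finitely generated over $\kk$ and $T$ is algebraically independent over $K_0$. A given element of $K\otimes K$ lies in $K\otimes K_0(T')$ for some finite $T'\subset T$. The localization $C'$ of this ring at the diagonal is Noetherian. The ring $C$ is a localization of the polynomial ring over $C'$ in the elements $1\otimes t-t\otimes1$, $t\in T\setminus T'$. Setting these equal to zero gives a local retraction $C\to C'$. Finiteness of the order now follows from Krull's intersection theorem in $C'$.

Since $\kk$ is perfect, $K$ is finite and separable over $\kk(U)$ for some transcendence basis $U$. Put $\overline x_u=1\otimes u-u\otimes1$ for $u\in U$. The ring $C$ is flat over $K\otimes\kk[U]=K[\overline x_u]$, and hence over $\kk[\overline x_u]$. The quotient of $K\otimes K$ by the $\overline x_u$ is $K\otimes_{\kk(U)}K$, a finite product of fields. So the $\overline x_u$ generate $\mm$.

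Localize $E$ at the diagonal by Lemma \ref{le:localization}, apply Lemma \ref{le:dilatation} to lifts $x_u$ of the $\overline x_u$, and complete. This gives $\EE$ with (a) and (b). In (c), the inverted elements act bijectively on each $M/s^mM$, and $x_uM\subset sM$. So the action extends uniquely through each of the three steps.
\end{proof}

Let $D=R[s^{-1}]$ be a quantized field and $K=\overline R$. If $M$ is a complete left $R$-module without $s$-torsion, then any lift $(m_i)$ of a $K$-basis of $M/sM$ is a {\it topological basis}: each element of $M$ is uniquely $\sum a_im_i$ with $a_i\in R$, $a_i\to0$.

\begin{lemma}[Commutator filtration]\label{le:PBW}
Let $\cQ\supset R$ be a complete flat algebra such that $\overline\cQ=K\langle Z\rangle$ is a free algebra over the central subfield $K$. Then there is a homomorphism of $\kk[s]$-algebras $\cQ\to R'$ which makes $R'[s^{-1}]$ an extension of $D$.
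\end{lemma}

\begin{proof}
Lift $Z$ to $\cQ$. Choose an ordered basis $(\ell_j)$ of the free Lie algebra in $\kk\langle Z\rangle$ consisting of Lie monomials, and put $\tilde\ell_j=s^{1-\deg\ell_j}\ell_j$. Then $[\tilde\ell_i,\tilde\ell_j]\in s\sum_l\kk\tilde\ell_l$. So the ordered monomials $m$ in the $\tilde\ell_j$ span a $\kk[s]$-algebra $\Lambda_0$, which contains $\kk\langle Z\rangle$. By the Poincar\'e-Birkhoff-Witt theorem, each element of $\cQ[s^{-1}]$ is uniquely a convergent sum $\sum a_mm$ with $a_m\in D$, and then $a_m\to0$. Let $\Lambda$ be the set of elements with all $a_m\in R$. It is the closure of $R\Lambda_0$, it contains $\cQ$, and $R\Lambda\Lambda_0\subset\Lambda$.

For $z\in Z$ consider the continuous derivation $\delta_z=s^{-1}\ad z$. We have $\delta_zR\subset\cQ$, since $K$ is central in $\overline\cQ$, and $\delta_z\Lambda_0\subset\Lambda_0$. Hence $\delta_z\Lambda\subset\Lambda$. The operator $s^{-1}\ad\tilde\ell_j$ is a Lie monomial in the $\delta_z$, so $[\tilde\ell_j,\Lambda]\subset s\Lambda$. It follows that $\Lambda_0\Lambda\subset\Lambda$, and by continuity $\Lambda$ is an algebra. Its reduction is commutative and has the ordered monomials as a $K$-basis. Thus $\overline\Lambda$ is a polynomial ring over $K$. Localize $\Lambda$ at the zero ideal.
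\end{proof}

\subsection{Proof of Theorem \ref{th:extensions}}\label{sec:proof extensions}

Denote the central uniformizer of $D$ by $t$ and the residue field by $K_1$, and let $v(t)=\gamma$. For $N\ge3$, adjoin a new central variable $s$ and give $D[s^{\pm1}]$ the Gauss valuation with $v(s)=\gamma/N$. The elements of nonnegative value form a flat algebra with reduction $K_1[\tau^{\pm1}]$, where $\tau$ is the class of $t/s^N$. Its commutators are divisible by $s^N$. Localizing at the zero ideal, we obtain an extension $R[s^{-1}]$ of $D$ with
$$[R,R]\subset s^3R,\qquad v(s)=\gamma/N,\qquad\overline R=K:=K_1(\tau)\ .$$
The embedding $\gr D=K_1[t^{\pm1}]\to K$, $t\mapsto\tau$, does not depend on $N$.

{\it Proof of (a) and (b).} Choose $N$ with $\rho=cv(s)$, $c\in\ZZ$. Adjoin a central variable $\lambda_0$ to $R$ and put $\lambda=s^c\lambda_0$. Localizing $R[\lambda_0]$ at the zero ideal proves (a). In (b), divide $p(\lambda)$ by a power of $s$ so that it lies in $R[\lambda_0]$ and has nonzero reduction. The reduction has at least two terms, so it has an irreducible factor $\pi\in K[\lambda_0]$ prime to $\lambda_0$. The domain $K[\lambda_0]$ is torsion-free, hence flat, over $\kk[\pi]$. Apply Lemma \ref{le:dilatation} to a lift of $\pi$, and localize at the zero ideal. The new residue field is a simple transcendental extension of $K[\lambda_0]/(\pi)$. In it $\lambda_0\neq0$ and $\pi=0$, which proves (b).

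{\it Proof of (c).} Choose a rational $r_1>r$ close to $r$, and $\eta>0$, such that
$$v(\Phi_j)+jr_1\ge v(\Phi_1)+r_1+\eta\qquad\text{for all }j\ne1\ .$$
The leading term of $\Phi_1$ is a nonzero element of $\gr D\otimes\gr D\subset K\otimes K$. Its order $e$ is finite and independent of $N$. Choose $N$ so that $ev(s)<\eta$ and $r_1=cv(s)$ with $c\in\ZZ$.

Apply Lemma \ref{le:diagonal} to $E=R\otimes_{\kk[s]}R^{\rm op}$. The resulting algebra $\EE$ is a left $E$-module, that is, an $R$-bimodule. Let $\TT$ be the completion of its tensor algebra over $R$. Since $R$ is a noncommutative discrete valuation ring, $\EE$ is flat over $R$ on both sides, so $\TT$ has no $s$-torsion. The left and right actions of $K$ on $\overline\EE$ agree. Thus $\overline\TT$ is the free algebra over the central field $K$ on the vector space $\overline\EE$.

Let $Y\in\TT$ be the element $1\in\EE$, placed in degree one. By Lemma \ref{le:diagonal}(b), $\Phi_1(s^cY)=s^m\ell$, where $\ell\in\EE\setminus s\EE$ and $mv(s)\le v(\Phi_1)+r_1+ev(s)$. By the choice of $N$, all other $\Phi_j(s^cY)$ lie in $s^{m+1}\TT$. Hence
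$$\phi:=s^{-m}\sum_j\Phi_j(s^cY)\in\TT,\qquad\overline\phi=\overline\ell\ne0\ .$$

By Lemma \ref{le:diagonal}(c), the bimodule $\TT$ is an $\EE$-module, and on $\EE\subset\TT$ the action is left multiplication. Consider the sub-bimodule $\mathcal N=\EE\cdot\phi$. Let $(e_\alpha)$ be a topological basis of $\EE$, and put $n_\alpha=e_\alpha\cdot\phi$. The elements of $\mathcal N$ are the convergent left $R$-combinations of the $n_\alpha$. The reductions $\overline n_\alpha=\overline e_\alpha\overline\ell$ are linearly independent over $K$, because $\overline\EE$ is a domain. Complete them to a basis of $\overline\EE$ by the reductions of a set $Z\subset\EE$. Then the words in the $n_\alpha$ and $Z$ form a topological basis of $\TT$.

Let $\mathcal J$ be the closed left $R$-span of the words containing some $n_\alpha$. We claim that $\TT\mathcal N\TT\subset\mathcal J$. Indeed, in a product $fnf'$ expand $f'$ in the basis and absorb its coefficients into $n$, using $\mathcal NR\subset\mathcal N$. Then expand the middle factor, absorb its coefficients into $f$, and expand the first factor. This proves the claim. So $\mathcal J$ is the closure of $\TT\mathcal N\TT$, a two-sided ideal containing $\phi$.

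The quotient $\cQ=\TT/\mathcal J$ has the words in $Z$ as a topological basis. It is therefore a complete flat algebra containing $R$, with $\overline\cQ=K\langle Z\rangle$. Lemma \ref{le:PBW} maps it to an extension of $D$. The image $z$ of $s^cY$ satisfies $v(z)\ge r_1>r$ and $\sum\Phi_j(z)=0$. \qed

\subsection{Proofs of Theorems \ref{th:FAC} and \ref{th:matrix equations}}\label{sec:main proofs}

\begin{proof}[Proof of Theorem \ref{th:FAC}]
For countable $\kk$, combine Corollaries \ref{cor:existence} and \ref{cor:FAC}. Let $\kk$ be uncountable, and take such an algebra over the algebraic closure of the prime field. For each $n$, the required property is a first-order sentence about a ring and its center. By compactness and the L\"owenheim-Skolem theorem, there is an elementary extension whose center has cardinality $|\kk|$. This center is algebraically closed and has the same characteristic as $\kk$, so it is isomorphic to $\kk$ by Steinitz's theorem.
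\end{proof}

\begin{proof}[Proof of Theorem \ref{th:matrix equations}]
We may assume that $P(0)$ is invertible. By Higman's linearization \cite{Hi}, elementary row and column operations over $\Omega\langle y\rangle$ turn $P\oplus I_l$ into a pencil for some $l$. After multiplication by a constant invertible matrix, this pencil is $1-MyM'$ for rectangular matrices $M,M'$ over $\Omega$. Put $A=M'M$. Over any ring, $1-MyM'$ is invertible if and only if $1-yA$ is. So $yA$ is not nilpotent over $\Omega\langle y\rangle$, and $A$ is not strictly triangularizable over $\kk$. Let $b\ne0$ be a singular eigenvalue of $A$. Then $1-b^{-1}A$ is singular, and so is $P(b^{-1})$.
\end{proof}

\subsection{Matrix values with large kernels}\label{sec:kernels}

\begin{proposition}\label{pr:approximation}
Suppose that $g_1,\ldots,g_q\in\kk\langle x_1,\ldots,x_m\rangle$ have a common zero in a quantized field. For every $\varepsilon>0$ there are $N\geq1$ and $X\in\Mat_N(\kk)^m$ with $\rk g_j(X)\le\varepsilon N$ for all $j$.
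\end{proposition}

\begin{proof}
As in Section \ref{sec:proof extensions}, we may assume that the zero lies in $R[s^{-1}]$ with $[R,R]\subset s^3R$. Put $K=\overline R$ and apply Lemma \ref{le:diagonal} to $E=K\otimes R$. We obtain a $K[s]$-algebra $\EE$ whose reduction is a polynomial ring over $K$, and a common zero $(s^{-c}b_1,\ldots,s^{-c}b_m)$ with $b_i\in\EE$. By Hilbert's Nullstellensatz, it suffices to find the matrices over $K$.

Fix $l\ge1$ and work in $\EE/s^l$. Lift the variables of $\overline\EE$ to a set $U$. For any total order on $U$, the ordered monomials form a basis over $K[s]/(s^l)$. Choose finite sets $U_0\subset\cdots\subset U_l$ in $U$ and an integer $C\geq1$ such that, with coefficients in $K[s]$:

$\bullet$ each $b_i$ is a polynomial of degree $\le C$ in $U_0$;

$\bullet$ for $u,u'\in U_i$ and $i<l$, the commutator $[u,u']$ is $s$ times a polynomial of degree $\le C$ in $U_{i+1}$.

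Order $U$ so that each $U_i$ is an initial segment. Let $V_{i,d}$ be the $K$-span of the elements $s^jw$, where $j\ge i$ and $w$ is an ordered monomial in $U_l$ with $\deg w-Cj\le d$. We claim that $uV_{i,d}\subset V_{i,d+1}$ for $u\in U_i$ and all $d\in\ZZ$.

We use descending induction on $i$, starting from $V_{l,d}=0$. Only the elements $s^iw$ need to be considered. Move $u$ to its place in $w$. It passes only letters of $U_i$, so the corrections have the form $w'f\,s^{i+1}w''$. Here $w=w'u'w''$, the word $w'$ is in $U_i$, and $f$ has degree $\le C$ in $U_{i+1}$. By the inductive hypothesis, each correction lies in $V_{i+1,d-1}$. This proves the claim.

Put $V_d=V_{0,d}$. Then $sV_d\subset V_d$ and $b_iV_d\subset V_{d+C}$. With $h=|U_l|$,
$$N:=\dim V_d=\sum_{j<l}\binom{d+Cj+h}{h}\ .$$
As $d\to\infty$, the space $V_{d-C'}$ has codimension $o(N)$ in $V_d$ for any fixed $C'$. The operator $S$ of multiplication by $s$ on $V_d$ has kernel of dimension $(1/l+o(1))N$. Choose an invertible $S'$ with $\rk(S'-S)=\dim\ker S$, and operators $B_i$ on $V_d$ which agree with $b_i$ on $V_{d-C}$. Put $X_i=S'^{-c}B_i$.

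The polynomial relations $s^{c\deg g_j}g_j(s^{-c}b)=0$ and $[s,b_i]=0$ hold for $S$ and the $B_i$ up to errors of rank $o(N)$. Replacing $S$ by $S'$ and moving its powers past the $B_i$, we obtain $\rk g_j(X)\le(C_0/l+o(1))N$, where $C_0$ depends only on $c$ and the $g_j$. Take first $l$ and then $d$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:kernel}]
Replacing $\kk$ by a countable algebraically closed subfield containing the coefficients of $P$, we may take $\Omega$ as in Corollary \ref{cor:existence}. If $P(0)$ is singular, take $X=0$. Otherwise the formal power series $P^{-1}$ has infinitely many nonzero homogeneous components. Choose linearly independent $a_1,\ldots,a_m\in\Omega$. The substitution $x_i=a_iy$ is injective in each degree, so $P(a_1y,\ldots,a_my)$ is not invertible over $\Omega\langle y\rangle$.

By Theorem \ref{th:matrix equations}, the system $P(x)u=0$ has a solution in $\Omega$ in which one coordinate of the column $u$ equals $1$. This solution lies in a quantized field. Apply Proposition \ref{pr:approximation}, taking the $x_i$ and the other coordinates of $u$ as unknowns. We obtain matrices $X_i$ and a block column $\mathbf U$, one of whose blocks is $I_N$, with $\rk(P(X)\mathbf U)\le\varepsilon N$. Since $\mathbf U$ is injective, $\dim\ker P(X)\ge(1-\varepsilon)N$.
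\end{proof}

\section{Appendix: Pairs of valuations and tensor products}\label{sec:appendix}

A {\it valuation} on a vector space $W$ is a map $\nu$ from $W\setminus\{0\}$ to a totally ordered set, extended by $\nu(0)=\infty$, such that $\nu(cw)=\nu(w)$ for $c\in\kk^\times$ and $\nu(w+w')\ge\min(\nu(w),\nu(w'))$. The order is opposite to that of \cite{BG}. A family $(b_i)$ of nonzero vectors is {\it adapted} if
$$\nu\Bigl(\sum c_ib_i\Bigr)=\min\{\nu(b_i):c_i\ne0\}\ .$$
Equivalently, its leading terms are linearly independent in $\gr W=\bigoplus_tW_{\ge t}/W_{>t}$.

\begin{lemma}\label{le:JH}
Any two valuations $\nu,\nu'$ on a finite-dimensional space have a common adapted basis. The multiset of values of $\nu$ on an adapted basis depends only on $\nu$.
\end{lemma}

\begin{proof}
Refine the two filtrations to complete flags. These define injective valuations with finitely many values. By \cite[Theorems 1.7 and 1.8]{BG}, two well-ordered injective valuations have a common adapted basis, and this basis realizes the JH-bijection between their values. Such a basis is also adapted to $\nu$ and $\nu'$. On any basis adapted to $\nu$, the value $t$ occurs $\dim W_{\ge t}/W_{>t}$ times.
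\end{proof}

\begin{lemma}\label{le:tensor}
Let $W$ and $W'$ carry valuations with values in the same ordered abelian group. There is a unique valuation on $W\otimes W'$ for which tensor products of adapted families are adapted and $\nu(w\otimes w')=\nu(w)+\nu(w')$. It is compatible with passage to subspaces, and $\gr(W\otimes W')=\gr W\otimes\gr W'$. If $(b_i)$ is adapted, then $\nu(\sum b_i\otimes w'_i)=\min(\nu(b_i)+\nu(w'_i))$, and likewise with the factors interchanged.
\end{lemma}

\begin{proof}
In finite dimension, use the filtration $\sum_{t+t'\ge c}W_{\ge t}\otimes W'_{\ge t'}$ and expand in adapted bases. An adapted basis of a subspace extends to an adapted basis of the whole space, which gives compatibility with subspaces. The general case follows by taking the union over finite-dimensional subspaces.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} A. Berenstein, D. Grigoriev, {\it Valuations, bijections, and bases}, arXiv preprint, May 2024.

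\bibitem{C1} P. M. Cohn, {\it On the embedding of rings in skew fields}, Proc. London Math. Soc. (3) {\bf 11} (1961), 511--530.

\bibitem{C2} P. M. Cohn, {\it Skew Fields: Theory of General Division Rings}, Encyclopedia Math. Appl. {\bf 57}, Cambridge University Press, 1995.

\bibitem{Hi} G. Higman, {\it The units of group-rings}, Proc. London Math. Soc. (2) {\bf 46} (1940), 231--248.

\bibitem{H} H. Hirai, {\it Computing the degree of determinants via discrete convex optimization on Euclidean buildings}, SIAM J. Appl. Algebra Geom. {\bf 3} (2019), 523--557.

\bibitem{Ka} M. Kapranov, {\it Noncommutative geometry based on commutator expansions}, J. Reine Angew. Math. {\bf 505} (1998), 73--118.

\bibitem{K1} P. S. Kolesnikov, {\it The Makar-Limanov algebraically closed skew field}, Algebra and Logic {\bf 39} (2000), 378--395.

\bibitem{K2} P. S. Kolesnikov, {\it Different definitions of algebraically closed skew fields}, Algebra and Logic {\bf 40} (2001), 219--230.

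\bibitem{L} A. I. Lichtman, {\it Valuation methods in division rings}, J. Algebra {\bf 177} (1995), 870--898.

\bibitem{ML} L. Makar-Limanov, {\it Algebraically closed skew fields}, J. Algebra {\bf 93} (1985), 117--135.

\bibitem{Mu} K. Murota, {\it Computing the degree of determinants via combinatorial relaxation}, SIAM J. Comput. {\bf 24} (1995), 765--796.

\bibitem{RV} L. H. Rowen, U. Vishne, {\it Makar-Limanov's problem on values of polynomials on matrices}, arXiv:2510.16825.

\bibitem{Vo} D. Voiculescu, {\it The coalgebra of the free difference quotient and free probability}, Int. Math. Res. Not. (2000), no. 2, 79--106.

\bibitem{W} R. M. W. Wood, {\it Quaternionic eigenvalues}, Bull. London Math. Soc. {\bf 17} (1985), 137--138.

\bibitem{YSY} S. Yan, H. Shen, J. Yang, {\it On the asymptotic Makar-Limanov rank conjecture}, arXiv:2610.06800.

\end{thebibliography}

\end{document}
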